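\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Convex hypersurfaces with singular spectrum]{Convex Hypersurfaces\\ with Purely Singular Continuous Spectrum}
\author{Claude}
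\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic spectral type of the Laplacian on the graph of a smooth convex function on $\R^n$. For every $n\ge3$, a Baire generic graph has positive sectional curvature and purely singular continuous spectrum $[0,\infty)$. Thus a complete metric of positive sectional curvature on $\R^n$ need not have any absolutely continuous spectrum.

The proof rests on two facts. First, convex deformations of a conical end can steer any outgoing wave into a single spherical harmonic, at all frequencies at once. Second, a branch of Laplace eigenvalues can become arbitrarily large along an increasing family of convex bodies. Together they reduce the problem to a Sturm--Liouville operator with a reflecting barrier.
\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

Our subject is the \emph{spectral type} of the Laplacian $H=-\Delta$ on a complete noncompact manifold of positive sectional curvature. Yau conjectured that in nonnegative sectional curvature the spectrum is $[0,\infty)$ and contains no eigenvalues (see \cite{yau} and \cite[Chapter VIII]{sy}). The first assertion is a theorem of Wang \cite{wang}, which needs only nonnegative Ricci curvature. The second was proved under symmetry assumptions or further curvature bounds in \cite{es,ef,dg}, and the spectrum is purely absolutely continuous on manifolds which are close enough to a cone at infinity \cite{don99,mel}. In general, eigenvalues do occur. Donnelly \cite{don08} found them in nonnegative Ricci curvature, and very recently Hua and Qin \cite{hq} disproved Yau's conjecture by a positively curved metric on $\R^3$ with infinitely many embedded eigenvalues. Singular continuous spectrum is known in other geometric settings: it is generic in a class of metrics on a cylinder \cite{sim96}, and it can be embedded in the absolutely continuous spectrum of an asymptotically hyperbolic manifold \cite{jl}.

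These examples leave open whether positive sectional curvature forces at least \emph{some} absolutely continuous spectrum. Classical mechanics suggests that it does. Busemann functions are convex \cite{cg}, so a geodesic which has started to move outwards never turns back. We show that the answer is nevertheless negative in every dimension $n\ge3$, and already for hypersurfaces of Euclidean space.

\begin{definition}
Let $\cC$ be the set of smooth convex functions $F\colon\R^n\to\R$, with the topology of locally uniform convergence of all derivatives. The graph of $F$, with the metric induced from $\R^{n+1}$, is denoted by $M_F$, and its nonnegative Laplacian by $H_F$. We call $F$ \emph{conical} if $F(x)=c|x|+c'$ for large $|x|$, with $c>0$.
\end{definition}

The space $\cC$ is completely metrizable. Each $M_F$ is complete, and by the Gauss equation it has positive sectional curvature if the Hessian of $F$ is positive definite. Our main result (Theorem \ref{th:main}) is that for $n\ge3$ and all $F$ in a dense $G_\delta$ subset of $\cC$ the Hessian is positive definite and
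\begin{equation}
\sigma_{\rm ac}(H_F)=\emptyset,\qquad \sigma_{\rm pp}(H_F)=\emptyset,\qquad \sigma_{\rm sc}(H_F)=[0,\infty).
\end{equation}
Moreover, $F$ can be made to agree on a given ball with any smooth function whose Hessian is positive definite.

We now outline the argument. By Simon's category method \cite{sim95}, it suffices to concentrate the spectral measure of one given vector on a set of small Lebesgue measure, by changing $F$ only far away. As in the theorem of Simon and Spencer \cite{ss}, this is done with a barrier. The difficulty is to build a barrier without destroying convexity.

Section \ref{sec:cone} recalls the outgoing profile of a wave on a conical end. In Section \ref{sec:deform} we find two convex deformations of the end, which act on profiles as a thin lens and as free paraxial propagation. In Section \ref{sec:control} we prove that these two operations generate all frequency dependent unitary operators on the sphere (Theorem \ref{th:control}). Hence any given wave can be steered into one spherical harmonic. The first step of that proof, which produces gradient flows, follows Beauchard and Pozzoli \cite{bp}. The use of Lie brackets to control a continuum of systems goes back to Li and Khaneja \cite{lk}.

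Section \ref{sec:eig} contains the geometric core of the paper. Laplace eigenvalues of the boundary of a convex body are not monotone under inclusion. This effect underlies the example in \cite{hq} and is familiar for Neumann eigenvalues of convex domains (see, e.g., \cite{fk}). We show that it can be accumulated without bound: there is an increasing family of convex bodies along which a smooth eigenvalue branch starts at a fixed spherical harmonic and ends as high as we please (Theorem \ref{th:branch}). The branch climbs by changing its quantum numbers at level crossings. For driven quantum systems this idea is due to Turaev \cite{tur}; see also \cite{bcms,djt}. The new point is that our bodies are only allowed to grow.

In Section \ref{sec:SL} we stack these bodies into a slowly widening convex end. On the chosen branch the Laplacian becomes a Sturm--Liouville operator whose potential is the eigenvalue, and this potential is the required barrier. The proof is completed in Section \ref{sec:sing}.

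Throughout, $n\ge3$, $\Sp$ is the unit sphere in $\R^n$, $B_R=\{|x|\le R\}$, and $|O|$ is the Lebesgue measure of $O\subset\R$. We regard $H_F$ as an operator in $L^2(\R^n)$ by multiplying functions by $(1+|\nabla F|^2)^{1/4}$. Its spectral measure at $f$ is $\mu_f^F$. Standard facts on Pr\"ufer angles and Weyl functions are taken from \cite[Chapter 9]{tes}, and those on support functions from \cite{sch}.

\section{Conical ends}\label{sec:cone}

\subsection{Dependence on $F$}
Self-adjoint operators which converge on a core of the limit operator converge in the strong resolvent sense \cite[Corollary VIII.1.6]{kato}. We shall also use the \emph{regularized maximum} $\frac12(a+b+\theta(a-b))$, where $\theta$ is smooth, even and convex and $\theta(t)=|t|$ outside a small interval. It is convex and nondecreasing in $a$ and $b$. The regularized minimum is defined similarly.

\begin{lemma}\label{lem:cont}
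{\rm(i)} If $F_j\to F$ in $\cC$, then $H_{F_j}\to H_F$ in the strong resolvent sense. In particular, $\mu_f^{F_j}\to\mu_f^F$ weakly.

{\rm(ii)} Every $F\in\cC$ agrees on any given ball with a conical function.
\end{lemma}

\begin{proof}
(i) The coefficients converge, and $C_c^\infty(\R^n)$ is a core because $M_F$ is complete.

(ii) For large $c$ the function $c(|x|-R-\frac12)$ is less than $F-1$ on $B_R$ and greater than $F+1$ near $|x|=R+1$. Take its regularized maximum with $F$ on $B_{R+1}$, and the function itself outside.
\end{proof}

Note that every neighborhood of $F$ contains all elements of $\cC$ which agree with $F$ on a sufficiently large ball.

\subsection{Outgoing profiles}
Let $F$ be conical. Outside a compact set the metric of $M_F$ is
\[
dr^2+\rho(r)^2g_{\Sp},\qquad r\ge r_0,
\]
where $\rho=|x|$ is an affine function of $r$ with slope $a\in(0,1)$. The coordinate $r$ is determined up to an additive constant. Fix a smooth function $\chi(r)$ which vanishes near $r_0$ and equals $1$ for $r\ge r_0+1$. For $\psi\in L^2(\R\times\Sp)$ set
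\[
J_t\psi=\chi(r)\rho(r)^{-(n-1)/2}\psi(r-t,\omega)\in L^2(M_F).
\]
Let $\wh\psi(k,\omega)$ be the unitary Fourier transform in $r$, and let $\mathcal K$ be the space of those $\psi$ for which $\wh\psi=0$ when $k<0$. The next lemma is a standard form of Friedlander's radiation field \cite{fr}.

\begin{lemma}\label{lem:profile}
If $F$ is conical, then $H_F$ is purely absolutely continuous, and there is an isometry $f\mapsto\psi_f^F\in\mathcal K$ such that
\[
\lim_{t\to+\infty}\big\|e^{-it\sqrt{H_F}}f-J_t\psi_f^F\big\|=0 .
\]
It transforms $\sqrt{H_F}$ into multiplication of $\wh\psi$ by $k$.
\end{lemma}

\begin{proof}
The Laplacian of a manifold with an exactly conical end has no singular spectrum \cite{mel,don99}. Let $H^e$ be the Dirichlet Laplacian on $\{r>r_0\}$. Then $H_F\chi-\chi H^e$ is a first order operator with compactly supported coefficients, so it becomes trace class when multiplied on both sides by spectral projections of bounded intervals. Also, $1-\chi$ has compact support. By the Belopol'skii--Birman theorem and the invariance principle \cite[Chapter 6]{yaf}, the wave operators for $\sqrt{H_F}$ and $\sqrt{H^e}$ exist and are complete.

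By separation of variables, $H^e$ is an orthogonal sum of half-line operators $-d^2/dr^2+c_\ell\rho^{-2}$. Their potentials are integrable, so the same results compare them with the free half-line operator, for which the assertion is immediate. The last claim follows by replacing $t$ with $t+t'$.
\end{proof}

A shift of $r$ multiplies $\wh\psi_f^F$ by a factor $e^{ikc}$. Such factors commute with all operators applied to profiles below.

\section{Deformations of the end}\label{sec:deform}

For real $b\in C^\infty(\Sp)$ and $s\in\R$ define unitary operators in $\mathcal K$ by
\begin{equation}\label{eq:gen}
\wh{P_b\psi}=e^{ikb(\omega)}\wh\psi,\qquad \wh{D_s\psi}=e^{is\Delta_{\Sp}/(2k)}\wh\psi .
\end{equation}

\begin{proposition}\label{prop:deform}
Let $F$ be conical and $f\in C_c^\infty(\R^n)$. Let $U=P_b$, or $U=D_s$ with $s>0$. Then there are conical functions $F_R$, which agree with $F$ on balls exhausting $\R^n$, such that $\psi_f^{F_R}\to U\psi_f^F$ as $R\to\infty$, for a suitable choice of the coordinates $r$.
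\end{proposition}

We normalize $r$ on $M_F$ by $\rho=ar$. The hypersurface $M_R=M_{F_R}$ will coincide with $M_F$ for $r\le R$, and $\rho_R(r)$ will denote $|x|$ on $M_R$.

\subsection{Approximate solutions}
Fix $\Psi$ with $\wh\Psi\in C_c^\infty((0,\infty)\times\Sp)$. We shall construct functions $v_R(t)$ on $M_R$ and $v(t)$ on $M_F$ with the following properties.
\begin{itemize}
\item[(a)] As $t\to\infty$, both $v_R-J_t\Psi_R$ and $\partial_tv_R+J_t\partial_r\Psi_R$ tend to zero in $L^2$, where $\partial_r\Psi_R\to U\partial_r\Psi$ as $R\to\infty$. The same holds for $v$, with $\Psi$ in place of $\Psi_R$.
\item[(b)] For fixed $t$, $v_R\to v$ and $\partial_tv_R\to\partial_tv$ in $L^2(\R^n)$.
\item[(c)] With $C$ independent of $R$,
\[
|(\partial_t^2-\Delta)v_R|\le C\big(r^{-2}+\eps_R(r)\big)\rho_R^{-(n-1)/2}(1+|r-t|)^{-3},
\]
where $\eps_R\ge0$ and $\sum_j\sup_{[j,j+1]}\eps_R\to0$ as $R\to\infty$.
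\end{itemize}

These properties imply the proposition. Indeed, splitting the $r$-axis into unit intervals, we get from (c) that
\begin{equation}\label{eq:source}
\limsup_{R\to\infty}\int_T^\infty\|(\partial_t^2-\Delta)v_R\|\,dt\le C/T .
\end{equation}
Put $u_R=e^{-it\sqrt{H_{F_R}}}f$ and $W_R(t)=\langle u_R,\partial_tv_R\rangle-\langle\partial_tu_R,v_R\rangle$, and define $W(t)$ in the same way on $M_F$. Then $|W_R'|\le\|f\|\,\|(\partial_t^2-\Delta)v_R\|$. By (a) and Lemma \ref{lem:profile},
\[
W_R(\infty)=-2\langle\psi_f^{F_R},\partial_r\Psi_R\rangle,\qquad W(\infty)=-2\langle\psi_f^{F},\partial_r\Psi\rangle .
\]
For fixed $T$ we have $W_R(T)\to W(T)$, by (b), Lemma \ref{lem:cont} and the equality $H_{F_R}f=H_Ff$ for large $R$. Hence \eqref{eq:source} gives $W_R(\infty)\to W(\infty)$. The functions $\partial_r\Psi$ are dense in $\mathcal K$, so $\psi_f^{F_R}\to U\psi_f^F$ weakly. All these vectors have norm $\|f\|$, and the convergence is strong.

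\subsection{The operator $D_s$}
Let $\beta$ be a smooth nondecreasing function with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. Define $\rho_R$ by
\[
\rho_R'(r)=a-(a-a_R)\beta(r-R),\qquad a_R=(saR)^{-1}.
\]
For large $R$ this function is concave and increasing. So $dr^2+\rho_R^2g_{\Sp}$ is the metric of a convex hypersurface of revolution, and the resulting $F_R$ is conical. The functions $\tau_R(r)=\int_R^r\rho_R^{-2}$ are uniformly bounded, and $\tau_R(\infty)\to s$. Put
\[
v_R=\chi\,\rho_R^{-(n-1)/2}\,(D_{\tau_R(r)}\Psi)(r-t,\omega).
\]
Define $v$ by the same formula with $\rho$ and $\tau(r)=-\int_r^\infty\rho^{-2}$. Then (a) and (b) hold with $\Psi_R=D_{\tau_R(\infty)}\Psi$.

After conjugation by $\rho_R^{(n-1)/2}$, the operator $-\Delta$ becomes
\begin{equation}\label{eq:sep}
-\partial_r^2-\rho_R^{-2}\Delta_{\Sp}+q,\qquad q=\rho_R^{-(n-1)/2}\big(\rho_R^{(n-1)/2}\big)''.
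\end{equation}
The amplitude $A=e^{i\tau_R(r)\Delta_{\Sp}/(2k)}\wh\Psi$ satisfies $2ik\partial_rA+\rho_R^{-2}\Delta_{\Sp}A=0$. So, where $\chi=1$, the error in the wave equation is the superposition of the functions $e^{ik(r-t)}(qA-\partial_r^2A)$. The factor in brackets and its $k$-derivatives are bounded by a constant times
\[
|\rho_R''|\rho_R^{-1}+(\rho_R'/\rho_R)^2+\rho_R'\rho_R^{-3}+\rho_R^{-4}.
\]
This is $O(r^{-2})$ for $r\le R$, $O(R^{-1})$ on $[R,R+1]$, and $O(R^{-2}\rho_R^{-2})$ for $r\ge R+1$. Integration by parts in $k$ gives (c).

\subsection{The operator $P_b$}
Choose a smooth function $\varrho(\sigma)$ with $\varrho=a\sigma$ for $\sigma\le1$, $\varrho''<0$ on $(1,2)$, and $\varrho'=a/2$ for $\sigma\ge2$. Let $Z(\sigma)=\int_0^\sigma(1-\varrho'^2)^{1/2}$. Since $Z''>0$ on $(1,2)$, there is $\zeta\in C_c^\infty(1,2)$ with $\int Z'\zeta'=1$. The end of $M_F$ consists of the points $(ar\omega,z_0+\sqrt{1-a^2}\,r)$. We replace it by
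\[
\big(R\varrho(r/R)\,\omega,\ z_0+RZ(r/R)+\zeta(r/R)b(\omega)\big).
\]
After scaling by $1/R$, this is an $O(1/R)$ perturbation of a fixed convex graph, supported where the Hessian is positive definite. So for large $R$ it defines a conical $F_R\in\cC$. Put
\[
\Phi=r+\beta(r/R)b(\omega),\qquad \beta(\sigma)=\int_0^\sigma Z'\zeta' .
\]
Thus $\Phi=r$ for $r\le R$ and $\Phi=r+b$ for $r\ge2R$. In the variable $\sigma=r/R$ the metric is
\[
R^2\big(d\sigma^2+\varrho^2g_{\Sp}+2R^{-1}Z'\,d\sigma\,d(\zeta b)+R^{-2}d(\zeta b)^2\big).
\]
For $R\le r\le2R$ this gives
\[
|d\Phi|^2=1+2R^{-1}(\beta'-Z'\zeta')b+O(R^{-2})=1+O(R^{-2}).
\]
Consequently, on the whole end,
\[
|d\Phi|^2=1+O(r^{-2}),\qquad \Delta\Phi+2\big\langle d\Phi,d\log\rho_R^{-(n-1)/2}\big\rangle=O(r^{-2}).
\]
Also $\langle d\Phi,dh\rangle=O(r^{-2})$ for each smooth function $h(\omega)$. Hence
\[
v_R=\chi\,\rho_R^{-(n-1)/2}\,\Psi(\Phi-t,\omega)
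\]
satisfies (c) with $\eps_R=0$. Properties (a) and (b) hold with $v=J_t\Psi$ and $\Psi_R=P_b\Psi$. This proves Proposition \ref{prop:deform}.\qed

\section{Control of outgoing waves}\label{sec:control}

Let $I\subset(0,\infty)$ be a compact interval. We let the operators \eqref{eq:gen} act on $\wh\psi\in L^2(I;L^2(\Sp))$. An operator in this space is \emph{decomposable} if it is given by a measurable family of operators in $L^2(\Sp)$, indexed by $k\in I$.

\begin{theorem}\label{th:control}
Every decomposable unitary operator is a strong limit of finite products of the operators $P_b$ and $D_s$, $s>0$.
\end{theorem}

\begin{proof}
Let $\cU$ be the set of unitary operators which are such limits. It is a strongly closed subsemigroup of the unitary group. Let $\mathfrak c$ be the set of self-adjoint $A$ with $e^{itA}\in\cU$ for all $t\ge0$. It is closed under strong resolvent limits, under conjugation by $U$ if $U^{\pm1}\in\cU$, and, by Trotter's formula \cite[Theorem VIII.31]{rs}, under essentially self-adjoint sums. It contains $\Delta_{\Sp}/k$ and $kb$ for smooth real $b$. By approximation almost everywhere, it contains $kb$ for every measurable real $b$.

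\emph{Step 1: passage to Euclidean space.} For smooth $b$ and $\lambda>0$, the set $\mathfrak c$ contains
\[
e^{-ik\lambda b}\Big(\frac{\Delta_{\Sp}}{k\lambda}+k\lambda|\nabla b|^2\Big)e^{ik\lambda b}
=\frac{\Delta_{\Sp}}{k\lambda}+i(2\nabla b\cdot\nabla+\Delta_{\Sp}b).
\]
Let $\lambda\to\infty$. Smooth functions form a core of the limit, so $\cU$ contains the unitary action of every gradient flow, in both time directions.

Identify $L^2(\Sp)$ unitarily with $L^2(\R^d)$, $d=n-1$, by stereographic projection. The gradient flow of the height function becomes the group of dilations $(S_\lambda u)(x)=\lambda^{-d/2}u(x/\lambda)$. On $C_c^\infty(\R^d)$ we have $\lambda^2S_\lambda^{-1}\Delta_{\Sp}S_\lambda\to\frac14\Delta_{\R^d}$ as $\lambda\to0$. Therefore $\Delta_{\R^d}/k\in\mathfrak c$.

\emph{Step 2: reversal of time.} Put $\xi=-ik^{-1}\nabla$. By Step 1,
\[
A=\Delta_{\R^d}/k-k|x|^2=-k(|\xi|^2+|x|^2)
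\]
belongs to $\mathfrak c$. For every $k$ its eigenvalues are the integers $-(2j+d)$, $j\ge0$. Hence $e^{2\pi iA}=1$, and $e^{itA}\in\cU$ for all real $t$. Conjugation by $e^{i\pi A/4}$ turns $x$ into $\pm\xi$. Conjugation by $e^{ik\langle Qx,x\rangle/2}$, with $Q$ real symmetric, turns $\xi$ into $\xi+Qx$.

\emph{Step 3: commutators.} Let $\mathfrak g$ be the set of bounded $A$ with $\pm A\in\mathfrak c$. By the product and commutator formulas it is a real vector space closed under $i[\cdot,\cdot]$. It is strongly closed, and hence, being convex, weakly closed. So $\mathfrak g_\C=\mathfrak g+i\mathfrak g$ is a weakly closed complex Lie algebra.

For $z=(\alpha,\beta)\in\R^{2d}$ let $W(z)=e^{i(\alpha\cdot x+\beta\cdot\xi)}$. We know that $kW(\alpha,0)\in\mathfrak g_\C$. The conjugations of Step 2 give $kW(0,\beta)$ and then $kW(Q\beta,\beta)$. Thus $kW(z)\in\mathfrak g_\C$ for all $z$. With $\Omega$ the standard symplectic form, the Weyl relations yield
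\[
[kW(z'),kW(z-z')]=-2ik^2\sin\Big(\frac{\Omega(z',z)}{2k}\Big)W(z).
\]
For $z\ne0$ the number $\Omega(z',z)$ is arbitrary. By uniqueness for the sine transform, the functions $k^2\sin(\tau/k)$, $\tau\in\R$, span a weak-$*$ dense subspace of $L^\infty(I)$. Therefore $g(k)W(z)\in\mathfrak g_\C$ for all $g\in L^\infty(I)$ and $z\neq0$, and by continuity also for $z=0$.

These operators span a $*$-algebra. Since the Weyl operators act irreducibly for each $k$, its commutant is $L^\infty(I)$. By the bicommutant theorem, $\mathfrak g_\C$ contains all decomposable operators. Finally, every decomposable unitary is $e^{iA}$ for a bounded decomposable self-adjoint $A$.
\end{proof}

\begin{corollary}\label{cor:steer}
Let $F$ be conical, $f\in C_c^\infty(\R^n)$, let $Y$ be a unit vector in $L^2(\Sp)$, and let $R,\eta>0$. Then there is a conical $F_1$, equal to $F$ on $B_R$, such that
\[
\big\|\wh\psi_f^{F_1}-c\otimes Y\big\|<\eta,\qquad c(k)=\|\wh\psi_f^F(k,\cdot)\|_{L^2(\Sp)} .
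\]
\end{corollary}

\begin{proof}
Choose $I$ so that the part of $\wh\psi_f^F$ outside $I$ has norm less than $\eta/4$. On $I$, some decomposable unitary maps $\wh\psi_f^F$ to $c\otimes Y$. Approximate it by Theorem \ref{th:control}, and apply Proposition \ref{prop:deform} to the factors one after another.
\end{proof}

\section{Eigenvalues of expanding convex bodies}\label{sec:eig}

\subsection{Bodies of revolution}
Write points of $\R^n$ as $(x_1,y)$ with $y\in\R^{p+1}$ and $p=n-2\ge1$. Let $\cB$ be the class of convex bodies with $C^1$ boundary which are invariant under $x_1\mapsto-x_1$ and under all orthogonal maps of $y$. For $K\in\cB$ let $\sigma$ be the distance on $\partial K$ to the nearer pole, and put $w(\sigma)=|y|$. The function $w$ is concave and $0\le w'\le1$.

Let $G$ be the group generated by $x_1\mapsto-x_1$, $y\mapsto-y$ and the orthogonal maps of $y$ which fix the $y_1$-axis. Let $Y_m$ be the real zonal harmonic of degree $m$ about this axis, and let $\lambda_m=m(m+p-1)$. The $G$-invariant functions on $\partial K$ split into the \emph{sectors} $\{U(\sigma)Y_m(y/|y|)\}$ with $m=0,2,4,\dots$. In sector $m$ the Laplacian acts as
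\[
-w^{-p}(w^pU')'+\lambda_mw^{-2}U,
\]
with $U$ regular at the pole and $U'=0$ at the equator $x_1=0$. Its eigenvalues are simple. We denote them by $\nu_{m,0}(K)<\nu_{m,1}(K)<\dots$ and call $(m,i)$ a \emph{label}. Hausdorff convergence within $\cB$ implies $C^1$ convergence of the boundaries, so each $\nu_{m,i}$ is continuous on $\cB$.

For the regular solution in sector $0$ at energy $k^2$, write $U=\varrho\cos\vartheta$ and $U'=-k\varrho\sin\vartheta$, with $\vartheta(0)=0$. Then
\begin{equation}\label{eq:prufer}
\vartheta'=k-\frac{pw'}{2w}\sin2\vartheta .
\end{equation}
The eigenvalue $\nu_{0,j}$ is less than, equal to, or greater than $k^2$ according as the value of $\vartheta$ at the equator is greater than, equal to, or less than $\pi j$.

We also need the first variation formula. Let a smooth hypersurface with second fundamental form $\mathrm{II}$ move with outward normal velocity $V$. The metric changes at the rate $2V\,\mathrm{II}$. So the derivative of $\int(\nabla u\cdot\nabla v-\nu uv)$, with $u,v,\nu$ fixed, equals $\int V\,T(u,v)$, where
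\begin{equation}\label{eq:T}
T(u,v)=(\operatorname{tr}\mathrm{II})(\nabla u\cdot\nabla v-\nu uv)-2\,\mathrm{II}(\nabla u,\nabla v).
\end{equation}
On a hypersurface of revolution, let $\kappa_1$ be the curvature of the meridian and $\kappa_2$ the other principal curvature. Then $\operatorname{tr}\mathrm{II}=\kappa_1+p\kappa_2$.

\begin{lemma}\label{lem:tip}
Let $P=\{x_1\le-|y|^2/2\}$. There are constants $y_0,\gamma_0>0$ and a smooth convex set of revolution $\wt P$ with the following properties. We have $P\subset\wt P\subset P+(1,0)$, and the boundaries coincide where $|y|\ge y_0$. For all $k$ near $1$, the angles at $|y|=y_0$ satisfy $\wt\vartheta\le\vartheta-\gamma_0$.
\end{lemma}

\begin{proof}
Take $k=1$. On $\partial P$ we have $w'/w\to0$, so by \eqref{eq:prufer} the regular solution $U$ has a zero. Away from the pole $\kappa_2>\kappa_1>0$. Hence $T(U,U)=(p\kappa_2-\kappa_1)U'^2>0$ at that zero.

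Move $\partial P$ along its normal by $tV$, where $V=V(\sigma)\ge0$ is a nonzero bump function supported where $T(U,U)>0$. Take $y_0$ beyond its support. With a dot denoting $d/dt$ at $t=0$, Green's formula gives
\[
0<\int V\,T(U,U)=\int_{|y|=y_0}(\dot U'U-U'\dot U)=-\int_{|y|=y_0}\varrho^2\dot\vartheta .
\]
So any small $t>0$ will do for $k=1$, and by continuity for $k$ near $1$.
\end{proof}

\subsection{Passing to a higher sector}
For bodies $K\subset K'$ in $\cB$ and labels $\alpha,\beta$ we write
\[
(K,\alpha)\to(K',\beta)
\]
in two cases. The first is $\alpha=\beta$. In the second, exactly one of the labels belongs to sector $0$, and $\nu_\alpha-\nu_\beta$ has strictly opposite signs at $K$ and $K'$. We call this relation a \emph{step}.

In the next proof the bodies are long cylinders with caps. Lengthening the cylinder hardly lowers the eigenvalues near the bottom of sector $m$. Pushing the tips outwards raises the eigenvalues of sector $0$. We switch between the two sectors so as to profit from both facts.

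\begin{lemma}\label{lem:ladder}
There is an even $m_0$ such that the following holds for every even $m\ge m_0$. From any pair $(K,(m,i))$ with $K\subset\{|y|\le1\}$, finitely many steps lead to a pair $(K',(m+2,0))$ with $K'\subset\{|y|\le1\}$.
\end{lemma}

\begin{proof}
Below, $m$ is large in terms of $p$ and the data of Lemma \ref{lem:tip}, and $L$ is large in terms of $m$. Let $K(L)\in\cB$ be the body whose meridian, from pole to equator, consists of three pieces: the part $|y|\le\frac12$ of the meridian of $m^{-1}P$, a circular arc on which $w$ rises to $1$, and a segment of length $L$ on which $w=1$. Define $\wt K(L)$ in the same way with $\wt P$. The bodies $K(L)$ increase with $L$, and
\[
K(L)\subset\wt K(L)\subset K(L+1/m).
\]
We work with energies $E=k^2$ in $[\lambda_m,\lambda_{m+3}]$. For these, $E-\lambda_m\le7m$ and $m\le k\le m+p+3$.

\emph{Sector $m$.} Impose Dirichlet conditions at $w=y_0/m$ and at the beginning of the segment. This lowers the number of eigenvalues not exceeding $E$ by at most $2$. The tip contributes no such eigenvalues, since there $\lambda_mw^{-2}\ge m^4/y_0^2>E$. So for both $K(L)$ and $\wt K(L)$ this number is
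\begin{equation}\label{eq:count}
N_0(E)+\frac L\pi\sqrt{E-\lambda_m}+\theta,\qquad -\tfrac12\le\theta\le\tfrac52,
\end{equation}
where $N_0$ is nondecreasing and depends neither on $L$ nor on the tip.

Let $e=\nu_{m,i}(K(L))\le\lambda_{m+2}+3$. Raising $E$ from $e$ by $70\sqrt m/L$ raises the middle term of \eqref{eq:count} by more than $4$. Therefore
\begin{equation}\label{eq:up}
\nu_{m,i+1}(K(L')),\ \nu_{m,i+1}(\wt K(L'))\ \le\ e+70\sqrt m/L\ \le\ e+1\qquad (L'\ge L).
\end{equation}
Next, the operator minus $\lambda_m$ has a nonnegative potential, which vanishes on the segment. Compressing a segment of length $L+\delta$ to length $L$ multiplies its Rayleigh quotients by at most $(1+\delta/L)^2$. By the min-max principle,
\begin{equation}\label{eq:down}
\nu_{m,i}(K(L+\delta))\ge e-2(e-\lambda_m)\delta/L\ge e-14m\delta/L .
\end{equation}

\emph{Sector $0$.} Let $\Theta(k,L)$ and $\wt\Theta(k,L)$ be the angles at the equators of $K(L)$ and $\wt K(L)$. Each is $kL$ plus a smooth function of $k$. So both $k$-derivatives lie in $(0,2L]$ for large $L$. We claim that
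\begin{equation}\label{eq:gain}
\wt\Theta(k,L)\le\Theta(k,L)-\gamma,
\end{equation}
with $\gamma>0$ independent of $m$ and $L$. By Lemma \ref{lem:tip} and scaling, the angles differ by at least $\gamma_0$ at $w=y_0/m$. From there on they solve the same equation \eqref{eq:prufer}. Put $g=w'/w$. The derivative of a solution with respect to its initial value is $\exp(-p\int g\cos2\vartheta)$. The function $g$ is nonincreasing, and on the range considered $0\le g\le m/y_0$ and $\int g^2\le m/y_0$. Using the identity
\[
2k\cos2\vartheta=(\sin2\vartheta)'+pg\sin2\vartheta\cos2\vartheta
\]
and integrating by parts, we get $|\int g\cos2\vartheta|\le(p+1)/y_0$. This proves \eqref{eq:gain}.

\emph{One cycle.} Suppose $e=\nu_{m,i}(K(L))\le\lambda_{m+2}+2$. Put $\delta=2\pi/m$ and $e_1=\nu_{m,i}(K(L+\delta))$. By \eqref{eq:up} and \eqref{eq:down},
\begin{equation}\label{eq:window}
e-28\pi/L\le\nu_{m,i}(K(L'))\le e+1\qquad(L\le L'\le L+\delta).
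\end{equation}
Hence $\sqrt{e_1}\ge\sqrt e-14\pi/(mL)$, and
\[
\Theta(\sqrt{e_1},L+\delta)-\Theta(\sqrt e,L)\ge m\delta-28\pi/m>\pi .
\]
So there is $j$ such that $\nu_{0,j}-\nu_{m,i}$ is positive at $K(L)$ and negative at $K(L+\delta)$. Let $L_1\in(L,L+\delta)$ be the last length at which this difference vanishes, and let $e_0=k^2$ be the common value there. By \eqref{eq:gain}, $\wt\Theta(k+\gamma/(3L_1),L_1)<\pi j$. For large $m$, this and \eqref{eq:up} give
\[
\nu_{0,j}(\wt K(L_1))>e_0+\frac{2\gamma m}{3L_1}>e_0+\frac{70\sqrt m}{L_1}\ge\nu_{m,i+1}(\wt K(L_1)).
\]
Take $L_2$ slightly greater than $L_1$. Then $\nu_{0,j}<\nu_{m,i}<\nu_{m,i+1}$ at $K(L_2)$, whereas $\nu_{0,j}>\nu_{m,i+1}$ at $\wt K(L_2)$. We obtain the steps
\begin{align*}
(K(L),(m,i))&\to(K(L_2),(0,j))\to(\wt K(L_2),(m,i+1))\\
&\to(K(L_2+1/m),(m,i+1)).
\end{align*}
Thus one cycle raises $i$ by $1$ and $L$ by at most $8/m$. By \eqref{eq:up} it raises the eigenvalue by at most $1$.

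\emph{Iteration.} The given body lies in $K(L)$ for large $L$, and $\nu_{m,i}(K(L))\to\lambda_m$ as $L\to\infty$. So we can start the cycles with an eigenvalue below $\lambda_{m+2}+1$. If the eigenvalue never exceeded $\lambda_{m+2}+1$, then after $N$ cycles \eqref{eq:count} would give
\[
i+N+1\le N_0(\lambda_{m+3})+\pi^{-1}(L+8N/m)\sqrt{7m}+3 .
\]
For $m\ge50$ this fails when $N$ is large. So we reach an eigenvalue $e$ in $(\lambda_{m+2}+1,\lambda_{m+2}+2]$.

Now perform only the first step of the next cycle. By \eqref{eq:window} we arrive at a pair $(K(L_2),(0,j))$ with
\[
\nu_{0,j}(K(L_2))>\lambda_{m+2}+\tfrac12>\lambda_{m+2}+\Big(\frac{\pi}{2L_2}\Big)^2\ge\nu_{m+2,0}(K(L_2)).
\]
As $L\to\infty$, $\nu_{0,j}(K(L))$ tends to $0$, while $\nu_{m+2,0}(K(L))\ge\lambda_{m+2}$. This provides the last step.
\end{proof}

\subsection{Branches of eigenvalues}
Let $h>0$ be the support function of a body with smooth, positively curved boundary. Parametrize the boundary by its outer normal $\omega\in\Sp$. Multiplication by the square root of the area density turns its nonnegative Laplacian into a self-adjoint operator $A_h$ in $L^2(\Sp)$. A variation $V$ of $h$ has normal velocity $V$.

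\begin{definition}\label{def:branch}
A \emph{branch} is a smooth family $(h_s,\nu_s,\phi_s)$, where $h_s$ is as above and $\phi_s$ is a real normalized eigenfunction of $A_{h_s}$ with eigenvalue $\nu_s$. We require that near each parameter value one of the following holds:
\begin{itemize}
\item[(a)] the bodies belong to $\cB$ and $\phi_s$ lies in a fixed sector;
\item[(b)] $h_s$ and $\phi_s$ are $G$-invariant, and $\nu_s$ is a simple eigenvalue in the space of $G$-invariant functions.
\end{itemize}
\end{definition}

A label can be changed at a crossing by going half way around it (cf.\ \cite{bcms}).

\begin{lemma}\label{lem:switch}
Let $K\in\cB$ be smooth and positively curved. Suppose that $\nu_\alpha(K)=\nu_\beta(K)$, where $\alpha$ belongs to sector $0$ and $\beta$ to a sector $m\ge2$. Then there is a branch on $[0,1]$, constant near the endpoints, which starts at $(K,\alpha)$, ends at $(K,\beta)$, and has $\sup|\partial_sh_s|$ as small as we wish.
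\end{lemma}

\begin{proof}
Let $\nu>0$ be the common eigenvalue. Finitely many labels have this eigenvalue, and they lie in distinct sectors. For an eigenfunction $u=UY_\ell$, the mean of $T(u,u)$ over a parallel is a positive multiple of
\[
(p\kappa_2-\kappa_1)U'^2+((p-2)\kappa_2+\kappa_1)\lambda_\ell w^{-2}U^2-\nu(p\kappa_2+\kappa_1)U^2 .
\]
Near the pole, $\kappa_{1,2}=\kappa+O(\sigma^2)$ with $\kappa>0$, $w=\sigma+O(\sigma^3)$, and we may take $U=\sigma^\ell(1+O(\sigma^2))$. The leading term of the displayed function is
\[
\begin{cases}
-(p+1)\kappa\nu,&\ell=0,\\
-2\kappa\nu\,\sigma^{2\ell},&\ell\ge2,\ p=1,\\
(p-1)\kappa(\ell^2+\lambda_\ell)\sigma^{2\ell-2},&\ell\ge2,\ p\ge2 .
\end{cases}
\]
In the second case we used $\kappa_2-\kappa_1=O(\sigma^2)$ and $U'^2-\ell^2w^{-2}U^2=O(\sigma^{2\ell})$. The orders of vanishing are distinct for distinct even $\ell$. By \eqref{eq:T}, the differentials of these eigenvalues on smooth bodies in $\cB$ are therefore linearly independent.

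It follows that arbitrarily $C^\infty$-close to $K$ there is $K^*\in\cB$ at which $\nu_\alpha=\nu_\beta$ and no other label has this eigenvalue. Let $h^*$ be its support function and let $u_\alpha,u_\beta$ be the normalized eigenfunctions on $\partial K^*$. By the same independence, there is a variation $V_1$ within $\cB$ with $d\nu_\alpha(V_1)=1$ and $d\nu_\beta(V_1)=-1$.

Put $V_2=T(u_\alpha,u_\beta)$. This function is smooth and $G$-invariant. The radial factor of $u_\alpha$ is proportional to $1-\nu\sigma^2/(2p+2)+O(\sigma^4)$, where $\nu$ and $\kappa$ now refer to $K^*$. So near the pole $V_2$ is a nonzero multiple of
\[
-\kappa\nu\Big(\frac{(p-1)m}{p+1}+p+1\Big)\sigma^mY_m+O(\sigma^{m+2}).
\]
In particular, $V_2\not\equiv0$.

Consider $h^*+\delta(V_1\cos t+V_2\sin t)$ for $0\le t\le\pi$. On $G$-invariant functions there are exactly two eigenvalues near $\nu$. Up to $O(\delta^2)$ they are the eigenvalues of
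\[
\nu+\delta\cos t\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\delta\sin t\,Q,
\]
where $Q$ is real symmetric and $Q_{12}=\int V_2^2>0$. This matrix is never scalar. Hence for small $\delta>0$ the two eigenvalues stay distinct. The upper one has label $\alpha$ at $t=0$ and label $\beta$ at $t=\pi$.

Now go linearly from $K$ to $h^*+\delta V_1$ with label $\alpha$, follow the upper eigenvalue along the half circle, and return linearly to $K$ with label $\beta$. Parametrize each piece so that it is constant near its endpoints.
\end{proof}

\begin{theorem}\label{th:branch}
There is a real normalized spherical harmonic $Y$ on $\Sp$ with the following property. For every $\Lambda>0$ there is a branch $(h_s,\nu_s,\phi_s)$, $s\in\R$, such that:
\begin{itemize}
\item[(i)] $h_s\equiv1$ and $\phi_s=Y$ for $s\le1$;
\item[(ii)] the branch is constant for $s\ge2$, and $\nu_2>\Lambda$;
\item[(iii)] $\partial_s(e^sh_s)>0$ everywhere.
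\end{itemize}
\end{theorem}

\begin{proof}
Let $Y$ be the eigenfunction of the unit sphere with label $(m_0,0)$. By Lemma \ref{lem:ladder}, finitely many steps lead from the unit ball with this label to a pair $(K,(m,0))$ with $K\subset\{|y|\le1\}$ and $\lambda_m>\Lambda$. Then $\nu_{m,0}(K)>\Lambda$.

Replace the support function $h$ of each body in this chain by
\[
(1-\tau)\int_{SO(n)}h(Q\omega)\varphi(Q)\,dQ+\tau .
\]
Here $\tau>0$ is small, and $\varphi$ is a smooth probability density concentrated near the identity and invariant under conjugation by $O(n)$. The new bodies are smooth and positively curved. The operation preserves symmetries, inclusions and the unit ball. By continuity it also preserves the finitely many strict inequalities involved.

Interpolate linearly between consecutive support functions; along these segments $\partial_sh_s\ge0$. In a step which changes the label, the two eigenvalues coincide somewhere on the segment. There we insert the loop of Lemma \ref{lem:switch}, reversed if necessary. Give each of the finitely many pieces a subinterval of $[1,2]$, make it constant near the endpoints, and match the signs of the eigenfunctions. If the loops are small enough, then $\partial_sh_s>-h_s$, which is (iii).
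\end{proof}

\section{Reduction to a Sturm--Liouville operator}\label{sec:SL}

From now on $Y$ is the harmonic of Theorem \ref{th:branch}. On a conical end $r\ge r_0$ put $Jg=\rho^{-(n-1)/2}g(r)Y(\omega)$. By \eqref{eq:sep}, for $g\in C_c^\infty(r_0,\infty)$,
\[
H_FJg=J(-g''+V_\infty g),\qquad V_\infty=\mathrm{const}\cdot\rho^{-2}.
\]
We now extend this identity, up to a small error, to an end which contains a barrier. The proof uses the first order correction of adiabatic perturbation theory (see, e.g., \cite{teu}).

\begin{proposition}\label{prop:mirror}
Let $F$ be conical, $R>r_0$ and $E_1>0$. There is a constant $C$ such that for every small $\eps>0$ there are $F_\eps\in\cC$, a number $L\in(R,C/\eps]$, and a smooth real function $V$ on $[r_0,L]$ with $|V|\le C$, which have the following properties.
\begin{itemize}
\item[(i)] $M_{F_\eps}$ coincides with $M_F$ up to $r=R$, and $V=V_\infty$ on $[r_0,R]$.
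\item[(ii)] Let $0\le E\le E_1$ and $g\in C_c^\infty(r_0,R)$. Suppose that $-w''+(V-E)w=g$, that $w$ vanishes near $r_0$, and that $w(L)=0$. Then there is $u\in C_c^\infty(M_{F_\eps})$ with
\[
\|u\|\le C\|w\|,\qquad \|(H_{F_\eps}-E)u-Jg\|\le C\eps^2\|w\| .
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The hypersurface.} Let $z$ be the height in $\R^{n+1}$. Let $z_1-1$ be the height at which $r=R$, and let $\rho_0$ be the radius of the cone at height $z_1$. Take the branch of Theorem \ref{th:branch} with $\Lambda=e^6\rho_0^2(E_1+2)$. By (i)--(iii) of that theorem, there is $b>1$ such that $\partial_s^2(e^sh_s)<b\,\partial_s(e^sh_s)$ everywhere. Put
\[
s(z)=b^{-1}\log\big(1+b\eps(z-z_1)\big).
\]
Since $s_{zz}=-bs_z^2$, the function $e^{s(z)}h_{s(z)}(\omega)$ is increasing and concave in $z$ for each $\omega$.

For $z\ge z_1-1$ let $\rho$ be the regularized minimum of $\rho_0e^{s(z)}$ and the radius of the cone. With a small regularization parameter independent of $\eps$, it equals the radius of the cone near $z_1-1$ and equals $\rho_0e^{s(z)}$ for $z\ge z_1+1$. Replace the section of the epigraph of $F$ at each height $z\ge z_1-1$ by the body with support function $\rho\,h_{s(z)}$. These support functions are concave in $z$, have positive $z$-derivative, and tend to infinity. We therefore obtain the epigraph of some $F_\eps\in\cC$.

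Extend $r$ by $dr=(1+\rho_z^2)^{1/2}dz$, and let $L$ be its value at $s=3$. Primes now denote $r$-derivatives. Put
\[
V=\rho^{-2}\nu_s+q,\qquad q=\rho^{-(n-1)/2}\big(\rho^{(n-1)/2}\big)'',
\]
with $V=V_\infty$ on $[r_0,R]$. Then $L\le C/\eps$ and $|V|\le C$. For $z\ge z_1+1$ and $r\le L$ we have $s^{(j)}=O(\eps^j)$, $q=O(\eps^2)$ and $V'=O(\eps)$.

\emph{The operator.} For $z\ge z_1+1$, parametrize the hypersurface by $(X(s,\omega),z)$, where $X(s,\omega)$ is the point of the section with outer normal $\omega$. The metric is
\[
(1+O(\eps^2))\,dr^2+2s'\,dr\,\beta_s+g_s .
\]
Here $g_s$ is the metric of the section and $\beta_s=\langle\partial_sX,d_\omega X\rangle$. Let $Z_s$ be the vector field dual to $\beta_s$ with respect to $g_s$. The inverse metric has components $1+O(\eps^2)$, $-s'Z_s+O(\eps^3)$ and $g_s^{-1}+O(\eps^2)$. Each $r$-derivative of a coefficient gains a factor $\eps$. So conjugation by the square root of the volume density turns $H_{F_\eps}$ into the operator
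\begin{equation}\label{eq:adiab}
\wt H=-\partial_r^2+\rho^{-2}A_{h_s}+q+s'B_s\partial_r+\eps^2Q
\end{equation}
in $L^2(dr\,d\omega)$. Here $B_s=2Z_s\cdot\nabla+\dv Z_s$, with the divergence taken with respect to $d\omega$, and $Q$ is a second order operator with uniformly bounded coefficients. Where $s\le1$, the hypersurface is rotationally symmetric and \eqref{eq:adiab} holds exactly with $B_s=Q=0$. This includes the region $z\le z_1+1$ of the end.

The operator $B_s$ is real and skew-symmetric, and it commutes with the symmetries of the family. Hence $2\partial_s\phi_s-B_s\phi_s$ is orthogonal to $\phi_s$. It also lies in the symmetry class in which $\nu_s$ is simple by Definition \ref{def:branch}. Therefore the equation
\begin{equation}\label{eq:corr}
(\rho_0e^s)^{-2}(A_{h_s}-\nu_s)\xi_s=2\partial_s\phi_s-B_s\phi_s
\end{equation}
has, locally in $s$, a solution which is smooth in $(s,\omega)$. A partition of unity in $s$ gives a global solution, independent of $\eps$ and vanishing for $s\le1$.

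\emph{The function $u$.} Put $u_0=w\phi_s+s'w'\xi_s$. Where $s\le1$, we have $(\wt H-E)u_0=gY$. Where $s\ge1$, we have $w''=(V-E)w$ and $w'''=(V-E)w'+V'w$. So \eqref{eq:adiab} gives
\begin{align*}
(\wt H-E)(w\phi_s)&=s'w'(B_s\phi_s-2\partial_s\phi_s)+O(\eps^2)(|w|+|w'|),\\
(\wt H-E)(s'w'\xi_s)&=s'w'\rho^{-2}(A_{h_s}-\nu_s)\xi_s+O(\eps^2)(|w|+|w'|).
\end{align*}
The main terms cancel by \eqref{eq:corr}. Since $V$ is bounded, in this region the $L^2$ norm of $w'$ and the supremum of $|w|$ are at most $C\|w\|$.

Finally, $V-E\ge1$ on the interval $[L',L]$ where $2\le s\le3$, and its length is at least $c/\eps$ with $c>0$. Since $w(L)=0$, the maximum principle gives $|w(r)|\le|w(L')|e^{-(r-L')}$ there. So $|w|+|w'|\le Ce^{-c/\eps}\|w\|$ on $[L-2,L]$. Cut $u_0$ off in this interval and undo the conjugation to obtain $u$.
\end{proof}

\section{Singular spectrum}\label{sec:sing}

\subsection{The reflection phase}
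Let $e_k$, $k>0$, be the solution of $-y''+V_\infty y=k^2y$ with $e_k(r)-e^{ikr}\to0$ as $r\to\infty$. Let $V$ be any bounded real function on an interval $[r_0,L]$, $L>R$, which equals $V_\infty$ on $[r_0,R]$. For $E=k^2$ we normalize the real solution $y_E$ of $-y''+Vy=Ey$, $y(L)=0$, by
\begin{equation}\label{eq:phase}
y_E=\re\big(e^{i\varphi(E)}e_k\big)\quad\text{on }[r_0,R],\qquad 0\le\varphi(E)<\pi .
\end{equation}
The next lemma is an instance of the value distribution theory of Breimesser and Pearson \cite{brp}.

\begin{lemma}\label{lem:equi}
Let $I\subset(0,\infty)$ be a compact interval and $0<\tau<1$. If $R$ is large enough, then for all such $V$ and $L$,
\[
|\{E\in I:|\sin\varphi(E)|<\tau\}|\le2\tau|I| .
\]
\end{lemma}

\begin{proof}
Take any sequence of such problems with $R\to\infty$. Their Weyl functions $m_j(\lambda)=y_\lambda'(r_0)/y_\lambda(r_0)$ map the upper half-plane into itself. Since $V_\infty$ is in the limit point case, they converge there to its Weyl function $m_\infty$. Moreover, $m_\infty(k^2+i0)=e_k'(r_0)/e_k(r_0)$ has positive imaginary part.

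Let $g$ be continuous on $\R\cup\{\infty\}$ and let $\wt g$ be its Poisson extension. The uniformly bounded harmonic functions $\wt g\circ m_j$ converge pointwise to $\wt g\circ m_\infty$. Poisson kernels span a dense subspace of $L^1(\R)$, so the boundary values converge weak-$*$. That is, $g(m_j(E))\to\wt g(m_\infty(E+i0))$ weak-$*$ on $I$.

For fixed $E$, the map
\[
\varphi\mapsto\re(e^{i\varphi}e_k'(r_0))/\re(e^{i\varphi}e_k(r_0))
\]
is a homeomorphism of $\R/\pi\mathbb Z$ onto $\R\cup\{\infty\}$, and it depends continuously on $E$. It carries $d\varphi/\pi$ to the harmonic measure at $m_\infty(E+i0)$. By the Stone--Weierstrass theorem, the distribution of $(E,\varphi(E))$ on $I\times\R/\pi\mathbb Z$ therefore converges weakly to $dE\,d\varphi/\pi$. The limit measure of $\{|\sin\varphi|\le\tau\}$ is $\frac2\pi|I|\arcsin\tau\le\tau|I|$.
\end{proof}

\subsection{Concentration of spectral measures}

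\begin{proposition}\label{prop:dense}
Let $F\in\cC$, let $f\in C_c^\infty(\R^n)$ be real with $\|f\|=1$, and let $R_0,\delta>0$. Then there are $\wt F\in\cC$, equal to $F$ on $B_{R_0}$, and an open set $O\subset\R$ such that
\[
|O|<\delta,\qquad \mu_f^{\wt F}(O)>1-\delta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of parameters.} By Lemma \ref{lem:cont} we may assume that $F$ is conical. Choose a compact interval $I\subset(0,\infty)$ whose interior has $\mu_f^F$-measure greater than $1-\delta/2$. After enlarging $R_0$, the same is true for every function in $\cC$ which agrees with $F$ on $B_{R_0}$. Fix $\eta\in(0,1)$ with
\begin{equation}\label{eq:eta}
25\eta<\delta/2,\qquad 6\sqrt\eta\,|I|<\delta .
\end{equation}
By Corollary \ref{cor:steer}, there are a conical $F_1$, equal to $F$ on $B_{R_0}$, and a function $\Psi(r)$ such that
\[
\|\psi_f^{F_1}-\Psi\otimes Y\|<\eta,\qquad \wh\Psi\in C_c^\infty(0,\infty),\qquad \wh\Psi(k)>0\ \text{ for }k^2\in I .
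\]
From now on $r$, $J$ and $V_\infty$ refer to $F_1$. Let $v(r)$ be $\Psi(r-T)$, smoothly cut off to $|r-T|<T/2$. By Lemma \ref{lem:profile}, for large $T$,
\begin{equation}\label{eq:packet}
\|e^{-iT\sqrt H}f-Jv\|<2\eta
\end{equation}
with $H=H_{F_1}$. Since $\wh\Psi(-k)=0$, we also have, uniformly in $k^2\in I$ and $\varphi$,
\begin{equation}\label{eq:overlap}
\int v\,\re(e^{i\varphi}e_k)\,dr=\sqrt{\pi/2}\;\wh\Psi(k)\,e^{-i(\varphi+kT)}+o(1),\qquad T\to\infty .
\end{equation}
Fix $T$ so large that \eqref{eq:packet} holds, the integral in \eqref{eq:overlap} is nonzero, and its quotient by its modulus differs from $e^{-i(\varphi+kT)}$ by less than $\eta$.

Next take $R$ so large that $v\in C_c^\infty(r_0,R)$, that the part $r\le R$ of $M_{F_1}$ covers $B_{R_0}$, and that Lemma \ref{lem:equi} holds with $\tau=\sqrt\eta$. By Lemma \ref{lem:cont} we can also ensure that \eqref{eq:packet} holds for every convex graph which contains this part. Apply Proposition \ref{prop:mirror} to $F_1$ with $E_1=\max I$. We shall take $\wt F=F_\eps$ with $\eps$ small. Write $H=H_{\wt F}$ and $\mu=\mu_f^{\wt F}$. The constants below do not depend on $\eps$ or on $E\in I$.

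\emph{Step 2: an approximate equation at each energy.} Let $y_E$ be as in \eqref{eq:phase}. Put
\[
\theta_E=\frac{\int vy_E}{|\int vy_E|},\qquad g_E=\im(\overline{\theta_E}\,v).
\]
Then $\int g_Ey_E=0$. Let $w_E$ be the solution of $-w''+(V-E)w=g_E$ which vanishes near $r_0$. Its Wronskian with $y_E$ vanishes to the right of the support of $v$. So there $w_E$ is a multiple of $y_E$, and by \eqref{eq:phase} the factor is bounded. Hence $w_E(L)=0$ and $\|w_E\|\le C(1+\|y_E\|)$. Proposition \ref{prop:mirror} provides $u_E$ with
\begin{equation}\label{eq:quasi}
\|u_E\|+\eps^{-2}\|(H-E)u_E-Jg_E\|\le C(1+\|y_E\|).
\end{equation}

We also have
\begin{equation}\label{eq:mean}
\int_I\|y_E\|^2\,dE\le C/\eps .
\end{equation}
Indeed, the polar angle of the vector $(y_E'(r_0),y_E(r_0))$ is monotone in $E$. Its derivative has modulus $\|y_E\|^2/(y_E(r_0)^2+y_E'(r_0)^2)$, and the denominator is bounded by \eqref{eq:phase}. The angle passes through a multiple of $\pi$ only at Dirichlet eigenvalues on $[r_0,L]$. Since $|V|\le C$, at most $CL$ of them lie in $I$.

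\emph{Step 3: summation over energies.} Divide $I$ into $N=\lceil\eps^{-2}\rceil$ disjoint intervals $I_j$ of length $\ell=|I|/N$. Let $\Pi_j$ be the corresponding spectral projections of $H$. Choose points $E_j\in I_j$, all in the same relative position, and put $\varphi_j=\varphi(E_j)$. Averaging over this position and using Markov's inequality, \eqref{eq:mean} and Lemma \ref{lem:equi}, we can arrange that
\begin{equation}\label{eq:sample}
\ell\sum_j\|y_{E_j}\|^2\le C/\eps,\qquad \ell\cdot\#\{j:|\sin\varphi_j|<\sqrt\eta\}\le6\sqrt\eta\,|I| .
\end{equation}
Since $\|\Pi_j(H-E_j)\|\le\ell\le C\eps^2$, it follows from \eqref{eq:quasi} and \eqref{eq:sample} that
\begin{equation}\label{eq:small}
\sum_j\|\Pi_jJg_{E_j}\|^2\le C\eps^4\sum_j\big(1+\|y_{E_j}\|^2\big)\le C\eps .
\end{equation}

Write $Jv=e^{-iT\sqrt H}f+d$, so that $\|d\|<2\eta$ by \eqref{eq:packet}. As $f$, $Y$ and $H$ are real,
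\[
Jg_{E_j}=S_j(H)f+\im\big(\overline{\theta_{E_j}}\,d\big),\qquad S_j(\lambda)=\im\big(\overline{\theta_{E_j}}\,e^{-iT\sqrt\lambda}\big).
\]
By the choice of $T$, we have $|S_j-\sin\varphi_j|\le2\eta$ on $I_j$ if $\eps$ is small. Hence
\[
|\sin\varphi_j|\,\|\Pi_jf\|\le2\eta\|\Pi_jf\|+\|\Pi_jd\|+\|\Pi_jJg_{E_j}\| .
\]
Taking $\ell^2$ norms in $j$ and using \eqref{eq:small}, we get for small $\eps$
\[
\sum_j\sin^2\varphi_j\ \mu(I_j)\le\big(4\eta+C\sqrt\eps\big)^2\le25\eta^2 .
\]
So the intervals with $|\sin\varphi_j|\ge\sqrt\eta$ have total $\mu$-measure at most $25\eta$. By \eqref{eq:eta} and \eqref{eq:sample}, the union of the remaining intervals has $\mu$-measure greater than $1-\delta$ and Lebesgue measure less than $\delta$. Let $O$ be a small open neighborhood of this union.
\end{proof}

\subsection{The generic spectral type}

\begin{theorem}\label{th:main}
Let $n\ge3$. There is a dense $G_\delta$ subset of $\cC$ such that for every $F$ in it:
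\begin{itemize}
\item[(i)] the Hessian of $F$ is positive definite, so that $M_F$ is a complete manifold of positive sectional curvature, diffeomorphic to $\R^n$;
\item[(ii)] the spectrum of $H_F$ is $[0,\infty)$ and is purely singular continuous.
\end{itemize}
Moreover, if $F_0\in\cC$ has positive definite Hessian and $R>0$, then some $F$ satisfying {\rm(i)} and {\rm(ii)} agrees with $F_0$ on $B_R$.
\end{theorem}

\begin{proof}
For the first assertion let $\cC'=\cC$ and $F_0=|x|^2$. For the second let $\cC'$ be the closed set of those $F\in\cC$ which agree with $F_0$ on $B_R$. In both cases $\cC'$ is a Baire space. Fix a countable set of real unit vectors $f\in C_c^\infty(\R^n)$ with dense span. For each such $f$ and each integer $j\ge1$ consider the following conditions on $F\in\cC'$:
\begin{itemize}
\item[(A)] the Hessian of $F$ is positive definite on $B_j$;
\item[(B)] $\mu_f^F(O)>1-1/j$ for some open set $O$ with $|O|<1/j$;
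\item[(C)] for some $T>0$,
\[
\iint\frac{d\mu_f^F(E)\,d\mu_f^F(E')}{1+T^2(E-E')^2}<\frac1j .
\]
\end{itemize}
Each condition defines an open set; for (B) and (C) this follows from Lemma \ref{lem:cont}(i). These sets are also dense. For (A), use $(1-\tau)F+\tau F_0$ with small $\tau>0$. For (B), use Proposition \ref{prop:dense}. As $T\to\infty$, the integral in (C) decreases to $\sum_E\mu_f^F(\{E\})^2$. So (C) holds for all conical functions by Lemma \ref{lem:profile}, and these are dense by Lemma \ref{lem:cont}(ii).

By Baire's theorem, all the conditions hold on a dense $G_\delta$ subset of $\cC'$. There, (A) gives (i), (B) shows that each $\mu_f^F$ is singular, and (C) shows that it has no atoms. Hence $H_F$ is purely singular continuous. Its spectrum is $[0,\infty)$ by Wang's theorem \cite{wang}, which applies to every complete noncompact manifold of nonnegative Ricci curvature.
\end{proof}

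\begin{remark}
(i) The assumption $n\ge3$ is used in Section \ref{sec:eig}. For $n=2$ the sections are convex curves, whose eigenvalues decrease under inclusion, so Theorem \ref{th:branch} has no analogue. We make no claim about surfaces.

(ii) The tips in Lemma \ref{lem:ladder} have the size of the wavelength to be reflected, and all energies have to be reflected. The proof therefore gives no upper bound on the curvature of $M_F$. It also does not decide whether a metric of positive sectional curvature can have pure point spectrum.
\end{remark}

\end{document}
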